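\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Ai}{\mathrm{Ai}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\title{An exact formula for Weil--Petersson volumes\\ of moduli spaces of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We express the Weil--Petersson volume of the moduli space of $n$-pointed curves of genus $g$, for all $g$ and $n$ and with arbitrary boundary lengths, as the sum of a convergent series. The first term carries the whole large genus expansion of Mirzakhani and Zograf. The following terms are smaller by factors of roughly $9^{-g},25^{-g},\dots$, and we find their exact asymptotics. We also show that the Mirzakhani--Zograf expansion itself diverges, and determine the growth of its coefficients. The proofs rest on a uniform bound for the resolvent of an explicit Cauchy operator.
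\end{abstract}

\section{Introduction and statement of results}

This paper is about the Weil--Petersson volumes
$$V_{g,n}(L)=\int_{\overline{\mathcal M}_{g,n}}\exp\Big(2\pi^2\kappa_1+\frac12\sum_{i=1}^nL_i^2\psi_i\Big),\qquad V_{g,n}=V_{g,n}(0),$$
of the moduli spaces of hyperbolic surfaces of genus $g$ with boundary lengths $L_1,\dots,L_n\ge0$ \cite{M}. We write $\chi=2g-2+n$, assume $\chi>0$, and put $A=1/(4\pi^2)$.

Mirzakhani and Zograf \cite{MZ} proved that for fixed $n$ and $g\to\infty$ there is an asymptotic expansion
\begin{equation}\label{mz}
V_{g,n}\sim C\,\frac{(2g-3+n)!\,(4\pi^2)^{2g-3+n}}{\sqrt g}\Big(1+\frac{c_n^{(1)}}g+\frac{c_n^{(2)}}{g^2}+\cdots\Big).
\end{equation}
The value $C=1/\sqrt\pi$, conjectured in \cite{Z}, was recently established by Wang et al.\ \cite{W} and by Liu and Xu \cite{LX}. The sharpest published approximation that we know of is \cite[Theorem 1.1]{W}. It is an expansion in $1/g$, uniform in $n$, whose truncation at a suitable order has relative error $O(e^{-ag})$ for some $a>0$.

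Our aim is to remove the error term altogether. Put
$$\varphi(z)=\frac{\sin2\pi z-2\pi z\cos2\pi z}{8\pi^3},\qquad p_i(z)=\frac{2\sinh L_iz}{L_i},$$
with $p_i(z)=2z$ if $L_i=0$. For $\hbar>0$ and $t=(t_1,\dots,t_n)$ near $0$, define
$$w(z)=\exp\Big(-\frac{2\varphi(z)}\hbar+\sum_{i=1}^nt_ip_i(z)\Big),\qquad
K_\Sigma f(\lambda)=\frac1{2\pi}\int_\Sigma\frac{w(z)f(z)}{\lambda+z}\,dz,$$
where $\Sigma$ is a contour. Let $\Lambda$ be the union of the three broken lines
$$\Lambda_1=[0,\tfrac12]\cup(\tfrac12+i\R_+),\qquad \Lambda_2=[0,\tfrac{-1+i}4]\cup(\tfrac{-1+i}4+i\R_+),\qquad\Lambda_3=\overline{\Lambda}_2,$$
each oriented away from $0$. On $L^2(\Lambda\cup\overline\Lambda)$ consider the operators
$$K^0=\frac{K_\Lambda+K_{\overline\Lambda}}2,\qquad J=\frac{K_\Lambda-K_{\overline\Lambda}}{2i},\qquad T=(1+K^0)^{-1}J.$$
We write $\partial_t$ for $\partial^n/\partial t_1\cdots\partial t_n$ evaluated at $t=0$.

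\begin{theo}\label{exact}
For every $\hbar>0$ the operator $T$ is well defined, is of trace class, and has spectral radius less than $5/6$. For all $g,n$ with $\chi>0$ and all $L_1,\dots,L_n\geq0$,
\begin{equation}\label{main}
V_{g,n}(L)=\frac2\pi\int_0^\infty\partial_t\tr\arctan T\;\frac{d\hbar}{\hbar^{\chi+1}}=\sum_{m=1,3,5,\dots}V^{[m]}_{g,n}(L),
\end{equation}
where
$$V^{[m]}_{g,n}(L)=(-1)^{\frac{m-1}2}\,\frac2{\pi m}\int_0^\infty\partial_t\tr T^m\;\frac{d\hbar}{\hbar^{\chi+1}}.$$
The series converges absolutely, and its terms are $O((5/6)^m)$.
\end{theo}

As in Rademacher's formula for the partition function, the convergent series is also an asymptotic one:

\begin{theo}\label{terms}
Fix $n$, $L$ and an odd $m$. As $g\to\infty$,
$$V^{[m]}_{g,n}(L)=(-1)^{\frac{m-1}2}\,\frac{2\,m^{n-1}}{\pi(8\pi)^{m/2}}\;\Gamma\Big(\chi-\frac m2\Big)\Big(\frac{4\pi^2}m\Big)^{\chi-\frac m2}\prod_{i=1}^n\frac{\sinh(L_i/2)}{L_i/2}\cdot\Big(1+O\Big(\frac1g\Big)\Big),$$
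and the last factor has a complete asymptotic expansion in powers of $1/g$. Moreover, the error made by stopping the series \eqref{main} before its term $V^{[m]}_{g,n}(L)$ is asymptotic to that term.
\end{theo}

For $m=1$ this recovers \eqref{mz} with $C=1/\sqrt\pi$. Taking $m=3$ as well, we get

\begin{coro}
For fixed $n$ and $L$, as $g\to\infty$,
$$\frac{V_{g,n}(L)}{V^{[1]}_{g,n}(L)}=1-\frac{9\sqrt3}{64\pi^3}\cdot\frac{9^{-g}}g\Big(1+O\Big(\frac1g\Big)\Big).$$
\end{coro}

In contrast, the series \eqref{mz} diverges:

\begin{theo}\label{div}
For every fixed $n\ge0$, as $k\to\infty$,
$$c_n^{(k)}=-\frac{\Gamma(k-\frac12)}{\pi^{5/2}\,(\log4)^{k-1/2}}\Big(1+O\Big(\frac1k\Big)\Big).$$
\end{theo}

\begin{rema}
{\rm The smallest term $|c_n^{(k)}|g^{-k}$ with $k$ large thus has order $4^{-g}/g$. Of any two consecutive high-order truncations of \eqref{mz}, at least one has relative error of this order or more. In this sense $V^{[1]}_{g,n}$ alone is exponentially more accurate than \eqref{mz}.}
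\end{rema}

\noindent{\bf Notes and remarks.}
\begin{itemize}
\item Theorem \ref{exact} has no restriction on $g$, $n$ or $L$. Theorems \ref{terms} and \ref{div} are for fixed $n$, and we do not claim the uniformity in $n$ obtained in \cite{W}. The terms $V^{[m]}_{g,n}$ are not elementary, since they involve the resolvent of $K^0$.
\item The role of the saddle point $z=1/2$ and of the action $A$ was pointed out by Saad, Shenker and Stanford \cite{SSS}. Eynard, Garcia-Failde, Gregori, Lewa\'nski and Schiappa \cite{E} studied the multi-instanton series and derived large genus asymptotics under a resurgence assumption. No such assumption is made here. For a Fredholm determinant in the supersymmetric theory see \cite{EMT}.
\item Formula \eqref{main} is a dispersion relation in the sense of Bender and Wu \cite{BW}. A local relation of this kind, with an error term, was used for Painlev\'e I in \cite{GIKM}. An exact relation requires the absence of poles in a whole half-plane, which is our main step (Proposition \ref{half}). It is an analogue of Dubrovin's conjecture on Painlev\'e I, proved by other methods in \cite{CHT}. Our estimate for real $\hbar$ is a quantitative relative of Zhou's vanishing lemma \cite{Zh}.
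\end{itemize}

\section{Intersection numbers and Cauchy operators}

{\bf Notation.} From now on $C$ and $c$ denote positive constants that may depend on $n$ and $L$ but not on $\hbar$. We allow complex $\hbar$, and set $t=0$ except when differentiating in $t$. Put
$$K^\alpha=K^0+\alpha J,\qquad \ell=\tfrac12+i\R.$$
Thus $K^{i}=K_\Lambda$ and $K^{-i}=K_{\overline\Lambda}$, and $J$ integrates over $\ell$ only. We write $K[q]$, $J[q]$ for the operators in which $w$ is replaced by $qw$. Finally, let
$$q_j(z)=\frac{2z^{2j+1}}{(2j+1)!!},\qquad\gamma_j=\frac{(-1)^j(2\pi^2)^{j-1}}{(j-1)!}.$$
Since $\varphi'(z)=z\sin(2\pi z)/2\pi$, we have
\begin{equation}\label{taylor}
2\varphi=q_1-\sum_{j\ge2}\gamma_jq_j,\qquad p_i=\sum_{d\ge0}\frac{L_i^{2d}}{2^d\,d!}\,q_d.
\end{equation}

\medskip\noindent{\bf Known results.} We use three facts about the numbers $\langle\tau_{d_1}\cdots\tau_{d_n}\rangle_g=\int_{\overline{\mathcal M}_{g,n}}\psi_1^{d_1}\cdots\psi_n^{d_n}$.

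\medskip\noindent({\bf I}) For $\chi>0$,
$$\int_{\overline{\mathcal M}_{g,n}}e^{2\pi^2\kappa_1}\prod_i\psi_i^{d_i}=\Big\langle\prod_i\tau_{d_i}\cdot\exp\sum_{j\ge2}\gamma_j\tau_j\Big\rangle_g.$$

\noindent({\bf II}) $\langle\tau_1\prod_{i=1}^n\tau_{d_i}\rangle_g=\chi\,\langle\prod_{i=1}^n\tau_{d_i}\rangle_g$ for $\chi>0$, and $\langle\tau_1\rangle_1=1/24$.

\medskip\noindent({\bf III}) For $x=(x_1,x_3,\dots)$ put
$$\mathcal F(x)=\sum_g\Big\langle\exp\sum_j(2j+1)!!\,x_{2j+1}\tau_j\Big\rangle_g,\qquad\xi(\lambda)=\sum_jx_{2j+1}\lambda^{2j+1},$$
and $[\lambda^{-1}]=(\frac1\lambda,\frac1{3\lambda^3},\dots)$. Let $k_\nu(\zeta)=\sqrt{2\zeta/\pi}\,e^\zeta\,\mathrm K_\nu(\zeta)$, where $\mathrm K_\nu$ is the Macdonald function, and let
$$f_0(\lambda)=k_{1/3}\Big(\frac{\lambda^3}3\Big)\sim1-\frac5{24\lambda^3}+\cdots,\qquad f_1(\lambda)=\lambda\,k_{2/3}\Big(\frac{\lambda^3}3\Big)\sim\lambda+\frac7{24\lambda^2}+\cdots.$$
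Let $W$ be the $\C[\lambda^2]$-span of these two asymptotic series. Then every Taylor coefficient in $x$ of $\exp\big(\xi(\lambda)+\mathcal F(x-[\lambda^{-1}])-\mathcal F(x)\big)$ belongs to $W$.

\medskip\noindent{\bf Contours.} In the coordinates $2\pi z=b+iv$,
\begin{equation}\label{reim}
\begin{aligned}
8\pi^3\re\varphi&=(\sin b-b\cos b)\cosh v-v\sin b\sinh v,\\
8\pi^3\im\varphi&=b\sin b\sinh v-(v\cosh v-\sinh v)\cos b.
\end{aligned}
\end{equation}
In particular $2\re\varphi=A\cosh v$ on $\ell$. Define $\beta(v)\in[0,\pi)$ by $1-\beta\cot\beta=v\tanh v$. Let $\Gamma$ be the union of the three curves
$$\Gamma_1=\{b=\beta(v),\ v\ge0\},\qquad\Gamma_2=-\overline\Gamma_1,\qquad\Gamma_3=-i\R_+,$$
oriented away from $0$. Both $\Gamma_j$ and $\Lambda_j$ lie in the region $\Omega_j$, where
$$\Omega_1=\{v\ge0,\ \beta(v)\le b\le\tfrac{5\pi}4\},\qquad\Omega_2=\{v\ge0,\ -\beta(v)\le b\le0\},\qquad\Omega_3=\overline\Omega_2.$$
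Let $R$ be the union of the three closed regions between $\Gamma_j$ and $\Lambda_j$.

\begin{lemm}\label{geom}
\begin{enumerate}[(i)]
\item We have $\varphi\in i\R_+$ on $\Gamma$, and $\re\varphi>0$ inside each $\Omega_j$. Also $R\cap(-R)=\{0\}$.
\item There is $\varepsilon>0$ such that $|w|\le1$ on $R$ for $0\le\arg\hbar\le\varepsilon$.
\item The bound $|w|\le\exp\big(-\frac{c|\varphi|}{(1+|z|)|\hbar|}\big)$ holds on $\Lambda$ for $0\le\arg\hbar\le\varepsilon$, and on $\Gamma$ for $\varepsilon/2\le\arg\hbar\le\pi-\varepsilon/2$.
\end{enumerate}
\end{lemm}

\begin{proof}
By \eqref{reim}, $\re\varphi$ is odd and $\im\varphi$ is even in $b$. For $0<b<\pi$ the sign of $\re\varphi$ is that of $1-b\cot b-v\tanh v$, and $\re\varphi>0$ for $\pi\le b\le5\pi/4$. The inequality $\im\varphi\geq0$ is clear on $\Gamma_3$, and on $\Gamma_1$ where $b\ge\pi/2$. On the rest of $\Gamma_1$ it follows from
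$$v\coth v-1\le v\tanh v=1-b\cot b<b\tan b.$$
As $1-b\cot b<b\tanh b$ for $0<b\le\pi/2$, the curve $\Lambda_2\setminus\{0\}$ lies inside $\Omega_2$. This gives (i).

On $\Lambda_1$ we have $0\le\arg\varphi<\pi/2$. On $\Lambda_2$ and $\Lambda_3$ the function $\arg\varphi$ tends to $\pm\pi/4$ at the origin and to $0$ at infinity, so $|\arg\varphi|\le\pi/2-2\varepsilon$ there for some $\varepsilon>0$. The maximum principle for the bounded harmonic function $\arg\varphi$ gives (ii). Part (iii) follows from the same inequalities and from $\re\varphi\ge c|\varphi|/(1+|z|)$ on $\Lambda_1$.
\end{proof}

On these contours $|\varphi|\asymp|z|^3$ for $|z|\le1$, $|\varphi|\asymp|z|e^{2\pi|\im z|}$ for $|z|\ge1$, and $p_i=O(|z|)$.

\medskip\noindent{\bf Basic properties of the operators.} David's theorem \cite{D} states that the Cauchy integral is $L^2$-bounded on curves whose length in any disc of radius $r$ is $O(r)$. Hence $K_\Sigma$ maps $L^2(\Sigma)$ to $L^2$ of any of our contours, or of $i\R$, with norm $O(\sup_\Sigma|w|)$. The function $K_\Sigma f$ is holomorphic off $-\Sigma$ and is $O(\dist(\lambda,-\Sigma)^{-1/2})$. This justifies, at $0$ and at infinity, our uses of Cauchy's theorem.

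\begin{lemm}\label{trace}
Let $q$ be a nonempty product of the $p_i$, or $q=2\varphi/\hbar$. In the two cases of Lemma \ref{geom}(iii), the trace norm satisfies
$$\|K[q]\|_1\le C\log^c(2+|\hbar|).$$
For $\hbar>0$ and $q$ any product of the $p_i$, including $q=1$,
$$\|J[q]\|_1\le Ce^{-A/\hbar}\log^c(2+\hbar).$$
\end{lemm}

\begin{proof}
Cut the contour $\Sigma$ into arcs $I$ of diameter at most $\frac12\dist(I,-\Sigma)$. This takes boundedly many arcs in each annulus $2^{-k-1}\le|z|\le2^{-k}$ and in each annulus $k+1\le|z|\le k+2$, $k\geq0$. Pick $z_I\in I$ and expand $1/(\lambda+z)$ in powers of $z-z_I$. The $k$th term is a rank one operator $L^2(I)\to L^2(\Sigma)$ of norm at most $C2^{-k}$. Therefore
\begin{equation}\label{whitney}
\|K[q]\|_1\le C\sum_I\sup_I|qw|.
\end{equation}
Since $q=O(|z|)$ near $0$, the decay of $w$ gives the first bound. The second follows from $|w|=e^{-A\cosh v/\hbar}$ on $\ell$.
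\end{proof}

\begin{lemm}\label{swap}
Let $0\le\arg\hbar\le\varepsilon$ and $s\in[0,1]$. An estimate $\|f\|\le M\|(1+sK_\Sigma)f\|$ on $L^2(\Sigma)$ for one of the contours $\Sigma=\Gamma,\Lambda$ implies the same estimate for the other, with $C(1+M)$ in place of $M$.
\end{lemm}

\begin{proof}
Let $(1+sK_\Gamma)f=\nu$. The functions $\Phi=K_\Gamma f$ and $\Psi=K_\Gamma\nu$ are holomorphic on $R\setminus\{0\}$, and $\Phi+sK_\Gamma\Phi=\Psi$. By Cauchy's theorem $K_\Gamma\Phi=K_\Lambda\Phi$ on $R\setminus\{0\}$. Hence $(1+sK_\Lambda)\Phi=\Psi$ on $\Lambda$, while $f=\nu-s\Psi+s^2K_\Lambda\Phi$ on $\Gamma$. This proves one implication, and the other is symmetric.
\end{proof}

\noindent{\bf Correlators.} Suppose that $1+sK$ is invertible for all $s\in[0,1]$, and let $r_1,\dots,r_n$ be odd functions, $n\geq 1$. Put
$$\langle r_1\rangle=\tr\big((1+K)^{-1}K[r_1]\big).$$
Define $\langle r_1,\dots,r_n\rangle$ by multiplying $w$ by $\exp\sum t_ir_i$ and differentiating $\langle r_1\rangle$ in $t_2,\dots,t_n$ at $t=0$. It is a finite sum of traces of products of $(1+K)^{-1}$ and the operators $K[\prod_{i\in I}r_i]$, $I\neq\emptyset$. These are the derivatives of ``$\log\det(1+K)$''. The determinant itself does not exist, because of the singularity of the kernel at the origin.

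If $K$ is replaced by $sK$, the correlator becomes analytic in $s$ near $[0,1]$. Its coefficient at $s^k$ is the absolutely convergent integral
\begin{equation}\label{cyc}
\frac{(-1)^{k-1}}{k(2\pi)^k}\int_{\Sigma^k}\prod_{i=1}^n\Big(\sum_{j=1}^kr_i(z_j)\Big)\prod_{j=1}^k\frac{w(z_j)\,dz_j}{z_j+z_{j+1}},\qquad z_{k+1}=z_1.
\end{equation}
So an identity proved for each power of $s$ remains true at $s=1$. We call this \emph{continuation in $s$}. It shows that correlators are symmetric, and that $\Gamma$ and $\Lambda$ give the same correlators for $\varepsilon/2\le\arg\hbar\le\varepsilon$, once invertibility is known.

\medskip\noindent{\bf References.}
\begin{itemize}
\item Formula ({\bf I}) is from \cite{KMZ}; see also \cite{MaZ}. Formula ({\bf II}) is the dilaton equation.
\item Statement ({\bf III}) is the Witten--Kontsevich theorem \cite{K} in the form due to Kac and Schwarz \cite{KS}.
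\item That determinants of this type are tau functions of the KdV equation goes back to Dyson \cite{Dy}.
\end{itemize}

\section{Invertibility in the upper half-plane}

We first treat $\hbar>0$. Let $H_+$ and $H_-$ be the Hardy spaces of the right and left half-planes, and let $P_\pm$ be the orthogonal projections of $L^2(i\R)$ onto them. For $h\in H_+$ put $h^*(z)=\overline{h(\bar z)}$. For $a>0$ let $\ell_a=[0,a]\cup(a+i\R_+)$.

\begin{lemm}\label{fr}
Let $u$ be a bounded function on $\ell_a$. Assume that $u\ge0$ on $[0,a]$ and $|u-u_0|\le\rho$ on $a+i\R_+$, where $u_0\ge0$ is a constant. Then for $h\in H_+$ and $\re\omega\ge0$,
$$\re\Big(\omega\int_{\ell_a}u\,hh^*\,dz\Big)\ge-\frac{|\omega|\rho}2\,\|h\|^2.$$
\end{lemm}

\begin{proof}
Since $hh^*$ is in the Hardy class $H^1$, its integral over $a+i\R_+$ equals its integral over $[a,\infty)$. Thus
$$\int_{\ell_a}u\,hh^*dz=\int_0^au|h|^2dx+u_0\int_a^\infty|h|^2dx+\int_a^{a+i\infty}(u-u_0)hh^*dz.$$
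The first two terms are nonnegative. The modulus of the third is at most $\frac\rho2\int_\R|h(a+iy)|^2dy\le\frac\rho2\|h\|^2$.
\end{proof}

\begin{lemm}\label{discs}
Let $\hbar>0$.
\begin{enumerate}[(i)]
\item On $\frac58+i\R_+$ we have $|w-\frac12|\le\frac58$.
\item There are constants $u_0>0$ and $\rho<1$, independent of $\hbar$, and a number $a=a(\hbar)>0$, such that $1/w$ is bounded for $0\le\re z\le a$ and $|1/w-u_0|\le\rho$ on $a+i\R_+$.
\end{enumerate}
\end{lemm}

\begin{proof}
(i) Here $b=5\pi/4$, and \eqref{reim} gives
$$\frac{\im\varphi}{\re\varphi}=\frac{v-(b+1)\theta}{b-1+v\theta},\qquad\theta=\tanh v.$$
This lies in $[-1,1]$, because $v(1-\theta)\le1$ and $(b+1)\theta-v-v\theta\le b\theta-\theta^2\le b-1$. So $w=e^{-x-iy}$ with $|y|\le x$, and
$$|w-\tfrac12|^2-\tfrac14=e^{-x}(e^{-x}-\cos y).$$
The right side is at most $0$ for $x\le1$, and at most $e^{-2}$ for $1\le x\le\pi/2$. For $x\geq\pi/2$ it is at most $e^{-\pi}+e^{-1-\pi/2}$, since $-\cos y\le x-\pi/2$. All three bounds are less than $9/64$.

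(ii) Write $1/w=e^{-\zeta}$, and put $\eta=4\pi^3\hbar$ and $X=v\sinh v$. We have $\cosh v\le1+X/2$ and $v\cosh v-\sinh v\le X\min(1,v)$. So for $0\le b\le1$ and $v\geq0$, formula \eqref{reim} yields
$$\eta\re\zeta\ge\tfrac12bX-b^3,\qquad\eta\,|\im\zeta|\le bX+2b^3+X\min(1,v).$$
The first inequality gives the boundedness of $1/w$. Let $r=\min(1,\eta^{1/3})$, and take $b=2\pi a=\delta r$ and $u_0=\delta/40$, where $\delta$ is a small absolute constant.

If $X\le\eta/4r$, then $\min(1,v)\le r$, so $|\im\zeta|\le1$ and $\re\zeta\ge-\delta^3$. As $2\cos1>1$,
$$|e^{-\zeta}-u_0|^2\le|e^{-\zeta}|^2-u_0|e^{-\zeta}|+u_0^2\le1-\delta/80.$$
If $X>\eta/4r$, then $\re\zeta\ge\delta/10$, and $|e^{-\zeta}-u_0|\le e^{-\delta/10}+\delta/40\le1-\delta/20$.
\end{proof}

\begin{prop}\label{real}
There is $M$ such that $\|(1+sK^\alpha)^{-1}\|\le M$ for all $\hbar>0$, $s\in[0,1]$ and complex $\alpha$ with $|\alpha|\le6/5$.
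\end{prop}

\begin{proof}
By the method of continuity in $s$, it suffices to show that $(1+sK^\alpha)f=\nu$ implies $\|f\|\le C\|\nu\|$.

\smallskip\noindent{\bf 1.} \emph{Reduction to the imaginary axis.} Write $K^\alpha=K'+N$, where
$$K'=K_{\Lambda_2\cup\Lambda_3},\qquad N=\tfrac{1-i\alpha}2K_{\Lambda_1}+\tfrac{1+i\alpha}2K_{\overline\Lambda_1}.$$
The operator $N$ takes values in $H_+$. The functions $\Phi=K^\alpha f$ and $\Psi=K^\alpha\nu$ are holomorphic off $-(\Lambda\cup\overline\Lambda)$ and satisfy
$$\Phi+sK'\Phi+sN\Phi=\Psi,\qquad f=\nu-s\Phi.$$
Let $F$ be the restriction of $\Phi$ to $i\R$, and define
$$(UF)(iy)=-i\sgn(y)\,w(-iy)F(-iy).$$
On $i\R$ we have $|w|=1$ and $w(z)w(-z)=1$, so $U$ is a self-adjoint unitary operator. In the integral $K'\Phi$, move $\Lambda_2$ and $\Lambda_3$ through $\Omega_2$ and $\Omega_3$ onto the imaginary axis. This gives
$$K'\Phi=-P_-UF\ \text{ for }\re\lambda\le0,\qquad K'\Phi=P_+UF\ \text{ on }\Lambda_1\cup\overline\Lambda_1.$$
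Put $G=-sP_+UF-sN\Phi\in H_+$. Then $\Phi=G+\Psi$ on $\Lambda_1\cup\overline\Lambda_1$, and in $L^2(i\R)$
\begin{equation}\label{sys}
F-sP_-UF+sNG=e_1,\qquad G+sP_+UF+sNG=e_2,
\end{equation}
with $\|e_1\|,\|e_2\|\le C\|\nu\|$. On $\Lambda_2\cup\Lambda_3$ we have $\Phi=\Psi+sP_-UF-sN\Phi$. It therefore suffices to bound $F$ and $G$.

\smallskip\noindent{\bf 2.} \emph{Bounding $F$ by $G$.} Let $h\in H_-$ and $k(z)=h(-z)$. Moving the contour to $\ell_a$ and using Lemmas \ref{fr} and \ref{discs}(ii), we get
$$-\langle Uh,h\rangle=2\re\int_0^{i\infty}\frac{kk^*}w\,dz\ge-\rho\|h\|^2.$$
So $1-sP_-UP_-\ge1-\rho$ on $H_-$. The first equation in \eqref{sys} splits into
$$P_+F=P_+e_1-sNG,\qquad(1-sP_-UP_-)P_-F=P_-e_1+sP_-UP_+F.$$
Hence $\|F\|\le C(\|G\|+\|\nu\|)$.

\smallskip\noindent{\bf 3.} \emph{Bounding $G$.} Cauchy's formula gives $\langle K_{\Lambda_1}G,G\rangle=Q$ and $\langle K_{\overline\Lambda_1}G,G\rangle=\overline Q$, where $Q=\int_{\Lambda_1}wGG^*dz$. Move $\Lambda_1$ to $\ell_{5/8}$ inside $\Omega_1$. By Lemmas \ref{fr} and \ref{discs}(i),
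$$\re\langle NG,G\rangle=\re\big((1-i\re\alpha)Q\big)\ge-\frac{\sqrt{61}}5\cdot\frac5{16}\|G\|^2=-\frac{\sqrt{61}}{16}\|G\|^2.$$
Subtracting the equations \eqref{sys} gives $G=(1-sU)F+e_2-e_1$. Since $1-sU\ge\frac12(1-sU)^2$, step 2 yields
$$\re\langle F,G\rangle\ge\tfrac12\|G\|^2-C\|\nu\|(\|G\|+\|\nu\|).$$
Pairing the first equation in \eqref{sys} with $G\in H_+$ gives $\langle F,G\rangle+s\langle NG,G\rangle=\langle e_1,G\rangle$. Therefore
$$\Big(\frac12-\frac{\sqrt{61}}{16}\Big)\|G\|^2\le C\|\nu\|(\|G\|+\|\nu\|).$$
As $\sqrt{61}<8$, we obtain $\|G\|\le C\|\nu\|$.
\end{proof}

\begin{prop}\label{half}
Uniformly in $s\in[0,1]$, the operator $(1+sK_\Gamma)^{-1}$ exists and is bounded for $\im\hbar>0$, and $(1+sK_\Lambda)^{-1}$ exists and is bounded for $0\le\arg\hbar\le\varepsilon$.
\end{prop}

\begin{proof}
By Lemma \ref{geom}(i), $|w|\le1$ on $\Gamma$ whenever $\im\hbar\ge0$. So $K(\hbar)=K_\Gamma$ has norm at most some $C_0$, is holomorphic for $\im\hbar>0$, and is strongly continuous up to $\R\setminus\{0\}$. Proposition \ref{real} with $\alpha=i$ and Lemma \ref{swap} give $\|(1+sK(x))^{-1}\|\le M_0$ for $x>0$ and $s\in[0,1]$. The same holds for $x<0$, by the symmetry $(z,\hbar)\mapsto(-\bar z,-\bar\hbar)$, which preserves $\Gamma$.

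Suppose that, for some $s$, the operator $\mathcal R(\hbar)=(1+sK(\hbar))^{-1}$ exists and is bounded on the open upper half-plane. The identity
$$\mathcal R(\hbar)\nu-\mathcal R(x)\nu=s\,\mathcal R(\hbar)\big(K(x)-K(\hbar)\big)\mathcal R(x)\nu$$
shows that $\mathcal R(\hbar)\nu$ is continuous up to $\R\setminus\{0\}$. By the Phragm\'en--Lindel\"of principle, $\|\mathcal R(\hbar)\|\le M_0$. A Neumann series then shows that the supposition holds for all $s'\in[0,1]$ with $|s'-s|\le1/(2M_0C_0)$. It holds for $s=0$, and hence for all $s\in[0,1]$.

The statement about $\Lambda$ follows from Lemma \ref{swap} and the method of continuity.
\end{proof}

\section{The exact formula}

In this section we identify the expansion of the correlators at $\hbar=0$ and prove Theorem \ref{exact}. Let $\Lambda^0$ be the union of the rays $\arg z=0,\pm3\pi/4$. Let $K_\Ai$ and $\langle\cdots\rangle_\Ai$ be the operator and the correlators for the contour $\Lambda^0$ and the weight $e^{-2z^3/3}$.

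\begin{lemm}\label{scale}
The operator $1+sK_\Ai$ is invertible for $s\in[0,1]$. If each $r_i$ is one of $p_1,\dots,p_n,2\varphi/\hbar$, then as $\hbar\to0^+$
$$\langle r_1,\dots,r_n\rangle\sim\sum_{k\ge0}\frac1{k!}\big\langle r_1(\hbar^{1/3}z),\dots,r_n(\hbar^{1/3}z),\underbrace{r,\dots,r}_{k}\big\rangle_\Ai,\qquad r=\sum_{j\ge2}\gamma_j\hbar^{\frac{2j-2}3}q_j,$$
where the right side is expanded formally in powers of $\hbar^{1/3}$.
\end{lemm}

\begin{proof}
Fix a small $z_0>0$ and replace $w$ by $0$ for $|z|>z_0$. This changes $K$ in operator norm, and $K[q]$ in trace norm, by $O(e^{-c/\hbar})$. The new operators are block triangular. Their correlators, and the boundedness of their resolvents, depend only on their compressions to $|z|\le z_0$. So we may replace $\Lambda$ by $\Lambda^0$.

Now substitute $\hbar^{1/3}z$ for $z$. This is a unitary equivalence, and by \eqref{taylor} the weight becomes $e^{-2z^3/3+r}$, cut off at $|z|=z_0\hbar^{-1/3}$. Its Taylor expansion in $\hbar^{2/3}$ has remainders $O(\hbar^{2N/3}|z|e^{-c|z|^3})$. Hence $K$ tends to $K_\Ai$ in norm, and the first claim follows from Proposition \ref{real}. The second follows from \eqref{whitney} and the Neumann series.
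\end{proof}

\begin{lemm}\label{airy}
We have $\langle q_{d_1},\dots,q_{d_n}\rangle_\Ai=\sum_g\langle\tau_{d_1}\cdots\tau_{d_n}\rangle_g$.
\end{lemm}

\begin{proof}
Let $K_x$ be the operator on $\Lambda^0$ with weight $w_x=e^{-2z^3/3+2\xi(z)}$, viewed as a formal power series in $x$. Let $\mathcal G(x)$ be the generating series of the correlators, so that $\mathcal G(0)=0$ and $\partial\mathcal G/\partial x_j=\tr((1+K_x)^{-1}K_x[2z^j])$. We must show that $\mathcal G=\mathcal F$. Put
$$f=1-(1+K_x)^{-1}K_x1,\qquad\text{so that}\qquad f=1-K_xf.$$
A hat will denote the asymptotic series as $\lambda\to+\infty$.

\smallskip\noindent{\bf 1.} We claim that
\begin{equation}\label{sato}
\exp\big(\mathcal G(x-[\lambda^{-1}])-\mathcal G(x)\big)=\hat f(\lambda).
\end{equation}
The shift of $x$ multiplies $w_x(z)$ by $(\lambda-z)/(\lambda+z)$. Conjugating the resulting kernel by the function $\lambda-z$ gives
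$$\frac{w_x(z)}{2\pi}\cdot\frac{\lambda-y}{(y+z)(\lambda+z)}=\frac{w_x(z)}{2\pi}\Big(\frac1{y+z}-\frac1{\lambda+z}\Big),$$
which is a rank one perturbation of the kernel of $K_x$.

Replace $K_x$ by $sK_x$ and restrict the contour to $\delta\le|z|\le1/\delta$. The Fredholm determinants then exist, and \eqref{sato} is the formula for the determinant of a rank one perturbation. By \eqref{cyc}, each coefficient in $s$, $x$ and $1/\lambda$ converges as $\delta\to0$. Continuation in $s$ proves \eqref{sato}.

\smallskip\noindent{\bf 2.} Let $\mathcal W$ be the space of locally square integrable functions $\Psi$ of polynomial growth on $\Lambda^0$ such that $(1+K_\Ai)\Psi$ is a polynomial. By Lemma \ref{scale}, this polynomial determines $\Psi$. The space $\mathcal W$ is stable under multiplication by $\lambda^2$, because $(\lambda^2-z^2)/(\lambda+z)$ is a polynomial. It contains the Taylor coefficients of $e^\xi f$, because those of $(e^{\xi(\lambda)+\xi(z)}-1)/(\lambda+z)$ are polynomials.

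The relation $\mathrm K_\nu(ye^{i\pi})+\mathrm K_\nu(ye^{-i\pi})=2\cos\pi\nu\,\mathrm K_\nu(y)$ and Cauchy's formula give, for $\nu=\frac13,\frac23$ (cf.\ \cite{B}),
$$k_\nu(\zeta)=1-\frac{\cos\pi\nu}\pi\int_0^\infty\frac{e^{-2y}k_\nu(y)}{\zeta+y}\,dy,\qquad|\arg\zeta|<\pi.$$
If $z_1,z_2,z_3$ are the cube roots of $3y$ and $\zeta=\lambda^3/3$, then
$$\sum_j\frac{dz_j}{\lambda+z_j}=\frac{dy}{\zeta+y},\qquad\sum_j\frac{z_j\,dz_j}{\lambda+z_j}=-\frac{\lambda\,dy}{\zeta+y}.$$
Rotating the rays of integration from $\pm3\pi/4$ to $\pm2\pi/3$, we obtain $(1+K_\Ai)f_0=1$ and $(1+K_\Ai)f_1=\lambda$. Comparing degrees, $\mathcal W=\C[\lambda^2]f_0+\C[\lambda^2]f_1$. Thus the Taylor coefficients of $e^\xi\hat f$ lie in $W$.

\smallskip\noindent{\bf 3.} The space $W$ contains no nonzero series that is $O(1/\lambda)$. So there is only one series $e^\xi(1+O(1/\lambda))$ with Taylor coefficients in $W$, as one sees by looking at the lowest degree in $x$ at which two such series differ. By ({\bf III}) and \eqref{sato}, $\mathcal G-\mathcal F$ is invariant under $x\mapsto x-[\lambda^{-1}]$.

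With $\deg x_j=j$, each homogeneous part of $\mathcal G-\mathcal F$ is then a polynomial with the same invariance. Sums of shifts $[\lambda^{-1}]$ are Zariski dense in any finite set of the variables, so these polynomials are constant. Hence $\mathcal G=\mathcal F$.
\end{proof}

Put $Y(\hbar)=\langle p_1,\dots,p_n\rangle$ if $n\ge1$, and $Y(\hbar)=\langle2\varphi/\hbar\rangle$ if $n=0$. A nonzero number $\langle\tau_{d_1}\cdots\tau_{d_N}\rangle_g$ satisfies $\sum(2d_i-2)/3=2g-2$. So Lemmas \ref{scale} and \ref{airy}, together with \eqref{taylor}, ({\bf I}) and ({\bf II}), give as $\hbar\to0^+$
\begin{equation}\label{exp}
Y(\hbar)\sim\begin{cases}\sum_{g:\ \chi>0}V_{g,n}(L)\,\hbar^{2g-2+n},&n\ge1,\\[3pt]\frac1{24}+\sum_{g\ge2}(2g-2)V_{g,0}\,\hbar^{2g-2},&n=0.\end{cases}
\end{equation}

\begin{proof}[Proof of Theorem \ref{exact}]
{\bf 1.} \emph{The dispersion relation.} Compute $Y$ on $\Lambda$ for $0\le\arg\hbar\le\varepsilon$, on $\Gamma$ for $\varepsilon/2\le\arg\hbar\le\pi-\varepsilon/2$, and on $-\overline\Lambda$ for $\pi-\varepsilon\le\arg\hbar\le\pi$. By Proposition \ref{half} and Lemma \ref{trace}, this defines a holomorphic function on the upper half-plane, continuous up to $\R\setminus\{0\}$, with
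$$|Y(\hbar)|\le C\log^c(2+|\hbar|),\qquad Y(-\bar\hbar)=(-1)^n\,\overline{Y(\hbar)}.$$
In particular \eqref{exp} holds on both real half-axes. Apply the Phragm\'en--Lindel\"of principle in a half-disc to the remainders divided by the appropriate power of $\hbar$. It follows that \eqref{exp} holds uniformly in the closed half-plane.

Integrate $\hbar^{-\chi-1}Y(\hbar)$ around a half-annulus, and let its radii tend to $0$ and $\infty$. The outer arc contributes $0$. On the inner arc all terms of \eqref{exp} integrate to zero, except the one of degree $\chi$. Therefore
\begin{equation}\label{disp}
\frac2\pi\int_0^\infty\im Y(\hbar)\,\frac{d\hbar}{\hbar^{\chi+1}}=\begin{cases}V_{g,n}(L),&n\ge1,\\ \chi\,V_{g,0},&n=0.\end{cases}
\end{equation}

\noindent{\bf 2.} \emph{The series.} Let $\hbar>0$. By Proposition \ref{real}, $T$ is well defined, and $1+\alpha T=(1+K^0)^{-1}(1+K^\alpha)$ has a uniformly bounded inverse for $|\alpha|\le6/5$. So the spectral radius of $T$ is less than $5/6$. By Lemma \ref{trace}, $T$ and its $t$-derivatives up to order $n$ have trace norm at most $Ce^{-A/\hbar}\log^c(2+\hbar)$.

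Thus $\partial_t\log\det(1+\alpha T)$ is holomorphic in $|\alpha|\le6/5$ and obeys a bound of the same form. Cauchy's inequalities give
\begin{equation}\label{geo}
\frac1m\,|\partial_t\tr T^m|\le C\,(5/6)^m\,e^{-A/\hbar}\log^c(2+\hbar).
\end{equation}
Put
$$\Theta=\tr\arctan T=\frac{\log\det(1+iT)-\log\det(1-iT)}{2i}=\sum_{m\ \rm odd}\frac{(-1)^{(m-1)/2}}m\tr T^m.$$
For a variation $\delta$ of $t$ or of $\hbar$,
$$\delta\log\det(1+\alpha T)=\tr\big((1+K^\alpha)^{-1}\delta K^\alpha\big)-\tr\big((1+K^0)^{-1}\delta K^0\big).$$
The correlators of $K^{-i}$ are the complex conjugates of those of $K^{i}$. Hence $\im Y=\partial_t\Theta$ for $n\ge1$, and $\im Y=\hbar\,d\Theta/d\hbar$ for $n=0$. Substitute this into \eqref{disp}, integrating by parts if $n=0$. This gives the first equality in \eqref{main}. The second equality and the bound on the terms follow from \eqref{geo}.
\end{proof}

\section{Large genus asymptotics of the terms}

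Let $\Omega$ be the component of $\{\re\varphi>0\}$ that contains $1/2$. It lies in the right half-plane and contains $\ell$. It does not meet $-(\Lambda\cup\overline\Lambda)$ or $-R$. For $\lambda,z\in\Omega$ put $e_z(y)=1/(y+z)$ and
$$S^\alpha(\lambda,z)=\frac1{\lambda+z}-\big(K^\alpha(1+K^\alpha)^{-1}e_z\big)(\lambda).$$
This is the analytic continuation of $(1+K^\alpha)^{-1}e_z$.

\begin{lemm}\label{kernel}
As $\hbar\to0^+$, there is an expansion
$$S^\alpha(\lambda,z)\sim\frac1{\lambda+z}+\sum_{k\ge1}\hbar^kS_k(\lambda,z)$$
whose coefficients do not depend on $\alpha$ and are polynomials in $1/\lambda$, $1/z$ and $t$. It holds uniformly on $\ell$ and on compact subsets of $\Omega$, and it may be differentiated in $t$ at $t=0$.
\end{lemm}

\begin{proof}
Cut off and rescale as in Lemma \ref{scale}, and expand $1/(\lambda+\hbar^{1/3}y)$ and $1/(z+\hbar^{1/3}y)$ in powers of $y$. The cutoff removes the dependence on $\alpha$. We obtain an expansion in positive powers of $\hbar^{1/3}$, whose coefficients are combinations of the numbers
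$$\int_{\Lambda^0}e^{-2y^3/3}\,y^{a_0}\,(1+K_\Ai)^{-1}K_\Ai[y^{a_1}]\cdots(1+K_\Ai)^{-1}y^{a_N}\,dy.$$
The exponent of $\hbar$ accompanying such a number is congruent to $(1+\sum a_j)/3$ modulo $\mathbb Z$. By continuation in $s$, we may compute the number on the rays $\arg y=0,\pm2\pi/3$. The substitution $y\mapsto e^{2\pi i/3}y$ then shows that it vanishes unless $3$ divides $1+\sum a_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{terms}]
With $z_j=\frac12+iy_j$ and $z_{m+1}=z_1$,
$$\tr T^m=\frac1{(4\pi)^m}\int_{\R^m}\prod_{j=1}^mw(z_j)\,S^0(z_j,z_{j+1})\,dy_j.$$
On $\ell$ we have $2\re\varphi=A\cosh2\pi y$ and $2\varphi=A+y^2/2+O(y^3)$. Also $p_i(\frac12)=\sinh(L_i/2)/(L_i/2)$. Laplace's method and Lemma \ref{kernel} therefore give
\begin{equation}\label{lap}
\partial_t\tr T^m\sim m^n\Big(\frac\hbar{8\pi}\Big)^{m/2}e^{-mA/\hbar}\prod_{i=1}^n\frac{\sinh(L_i/2)}{L_i/2}\cdot\big(1+a_1\hbar+a_2\hbar^2+\cdots\big).
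\end{equation}
By \eqref{geo}, for any fixed $\hbar_0>0$ the range $\hbar\ge\hbar_0$ contributes $O(\hbar_0^{-\chi})$ to all the terms of \eqref{main} together. This is negligible. The formula
$$\int_0^\infty\hbar^{a-\chi-1}e^{-mA/\hbar}\,d\hbar=\Gamma(\chi-a)(mA)^{a-\chi}$$
now turns \eqref{lap} into the stated expansion of $V^{[m]}_{g,n}(L)$.

For $\hbar\le\hbar_0$ with $\hbar_0$ small, the trace norm bounds give $\sum_{j\ge m+2}|\partial_t\tr T^j|\le Ce^{-(m+2)A/\hbar}$. So the terms after $V^{[m]}_{g,n}(L)$ add up to $O(\Gamma(\chi)((m+2)A)^{-\chi})$, which is exponentially smaller than $V^{[m]}_{g,n}(L)$.
\end{proof}

\begin{rema}
{\rm As a check, take $n=0$. Then $S_1(z,z)=-\frac{17}{24z^4}-\frac{\pi^2}{12z^2}$, and for $m=1$ one finds $a_1=-\frac{68}3-\frac{5\pi^2}6$. This gives $c_0^{(1)}=\frac7{12}-\frac{17}{6\pi^2}$, the value recorded in \cite{MZ}.}
\end{rema}

\section{Growth of the coefficients}

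In this section $L=0$, and we prove Theorem \ref{div}. Write \eqref{lap} for $m=1$ as $e^{-A/\hbar}\sum_ky_k\hbar^{k+1/2}$, and put
$$H_1(\sigma)=\sum_{k\ge0}\frac{y_k\,\sigma^{k+1/2}}{\Gamma(k+\frac32)},\qquad H=H_1'.$$
By Theorem \ref{terms} and Euler's beta integral, the asymptotic series of $V_{g,n}$ is obtained by integrating $\frac2\pi\Gamma(\chi)H(\sigma)(A+\sigma)^{-\chi}$ term by term over $\sigma>0$. Substitute $A+\sigma=Ae^\theta$ and compare with \eqref{mz}. With $c_n^{(0)}=1$, this gives
\begin{equation}\label{gen}
\sum_{k\ge0}\frac{2^{k+1/2}\,c_n^{(k)}}{\Gamma(k+\frac12)}\,\theta^k=\frac2{\sqrt\pi}\,e^{(3-n)\theta}\sqrt\theta\;H\big(A(e^\theta-1)\big).
\end{equation}
We shall find the singularity of the right side that is closest to $0$. For $z\in\Omega$ define
$$E^\pm(z;\hbar)=\partial_t\big(e^{2z\sum t_i}\,S^{\pm i}(z,z)\big)\sim\sum_{k\geq0}E_k(z)\hbar^k,\qquad B(z,\sigma)=\sum_{k\geq0}E_k(z)\frac{\sigma^k}{k!}.$$

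\begin{lemm}\label{borel}
The function $B$ is holomorphic for $z\in\Omega$ and $-\min(A,2\re\varphi(z))<\re\sigma<A$. Moreover,
$$B(z,\sigma)=\sum_{j=0}^2b_j(z)(A-\sigma)^{j+1/2}+B_1(z,\sigma),\qquad b_0(\tfrac12)=\frac{2^n}{\sqrt2\,\pi},$$
where the $b_j$ are holomorphic and $B_1$ is of class $C^3$ up to the line $\re\sigma=A$.
\end{lemm}

\begin{proof}
All estimates below are locally uniform in $z$. As with the correlators, we may replace $\Lambda$ by $\Gamma$ in the definition of $E^+$. By Proposition \ref{half}, $E^+$ extends to a bounded holomorphic function on $\{|\hbar|<1,\ 0<\arg\hbar<\pi-\varepsilon/2\}$.

Near the negative axis we use the symmetry $(z,\hbar,t)\mapsto(-\bar z,-\bar\hbar,-t)$. It moves the pole of $e_z$ to $\bar z$, which may lie in $R$, so we modify $\Lambda_1$. Fix $0<r<\min(A,2\re\varphi(z))$. By \eqref{reim}, $\re\varphi$ increases with $b$ on $[\beta(v),\pi]$. Let $\Lambda_1'$ follow the real axis until $2\varphi=r$, then the level curve $2\re\varphi=r$ up to a height greater than $|\im z|$, then a horizontal segment to $\ell$, and then $\ell$.

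Lemma \ref{swap} applies equally to $\Lambda'=\Lambda_1'\cup\Lambda_2\cup\Lambda_3$, and the region between $\Gamma$ and $\Lambda'$ contains neither $z$ nor $\bar z$. Hence $E^+$ is bounded and holomorphic on the whole upper half of the unit disc, and continuous up to the real points $\hbar\neq0$. The same holds for $E^-(z;\hbar)=\overline{E^+(\bar z;\bar\hbar)}$ on the lower half.

Let $\Delta(z;x)=E^+(z;x)-E^-(z;x)$ for real $x$. For $x<0$ the two terms are computed, after the symmetry, on $\overline{\Lambda'}$ and $\Lambda'$. These contours differ only where $2\re\varphi\ge r$, so $\Delta=O(e^{-r/|x|})$. For $x>0$ the resolvent identity gives
$$S^{i}(z,z)-S^{-i}(z,z)=-\frac{2i}{4\pi}\int_\R S^i(z,z')\,w(z')\,S^{-i}(z',z)\,dy,\qquad z'=\tfrac12+iy.$$
By Lemma \ref{kernel} and Laplace's method,
$$\Delta=x^{1/2}e^{-A/x}\big(\Delta_0(z)+\Delta_1(z)x+\Delta_2(z)x^2+O(x^3)\big),\qquad\Delta_0(\tfrac12)=-\frac{2^{n+1}i}{\sqrt{8\pi}}.$$

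The functions $E^\pm$ differ from $\frac1{2\pi i}\int_{-1}^1\Delta(z;x)\frac{dx}{x-\hbar}$ by a single function holomorphic near $\hbar=0$. Therefore
$$B(z,\sigma)=\frac1{2\pi i}\int_{-1}^1\Delta(z;x)\,e^{\sigma/x}\,\frac{dx}x+(\text{an entire function of }\sigma).$$
Finally, $\int_0^1x^{j-1/2}e^{(\sigma-A)/x}dx$ equals $\Gamma(-j-\frac12)(A-\sigma)^{j+1/2}$ plus an entire function. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{div}]
The set $\mathcal D=\{Ae^\theta:|\theta|\le\log2\}$ is convex and contains $A$. Its points have real part between $A/2$ and $2A$, and the value $2A$ is attained only at the point $2A$.

Define $z(u)=\frac12+i\sqrt2\,u+\cdots$ by $2\varphi(z(u))=A+u^2$. The critical points of $2\varphi$ in the right half-plane are $z=j/2$, with critical values $(-1)^{j+1}jA$. There are no finite asymptotic values, since $|\varphi|\to\infty$ on the boundaries of the squares $|\re z|,|\im z|\le N$, $N\in\mathbb N$. So $z(u)$ continues holomorphically to a neighbourhood of the star-shaped set $\{u:A+u^2\in\mathcal D\}$, with values in $\Omega$.

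The series $\sum y_k\hbar^{k+1/2}$ is the termwise Gaussian integral of
$$\frac1{4\pi i}\,e^{-u^2/\hbar}\sum_kE_k(z(u))\hbar^k\,z'(u).$$
Comparing coefficients by means of the beta integral, we get
\begin{equation}\label{conv}
H_1(\sigma)=\frac1{4\pi i}\int_{-\sqrt\sigma}^{\sqrt\sigma}B\big(z(u),\sigma-u^2\big)\,z'(u)\,du.
\end{equation}
Let $A+\sigma\in\mathcal D$ and $u^2\in[0,\sigma]$. Then $\re(\sigma-u^2)>-\min(A,A+\re u^2)$, because $\re\sigma\ge-A/2$. Also $\re(\sigma-u^2)<A$, unless $\sigma=A$ and $u=0$. By Lemma \ref{borel}, $H_1(\sigma)/\sqrt\sigma$ is holomorphic at every point of $\mathcal D-A$ other than $\sigma=A$.

Put $\delta=A-\sigma$. For $h$ holomorphic and $\delta$ small, the integral of $h(u)(\delta+u^2)^{j+1/2}$ over $[-\sqrt\sigma,\sqrt\sigma]$ has the form $h_1(\delta)+h_2(\delta)\,\delta^{j+1}\log\delta$, with $h_1,h_2$ holomorphic. For $j=0$ one has $h_2(0)=-h(0)/2$. So \eqref{conv} and Lemma \ref{borel} show that, for $\sigma\in\mathcal D-A$ near $A$,
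$$H(\sigma)=\Big(\frac{2^n}{8\pi^2}+c'\delta+c''\delta^2\Big)\log\delta+(\text{a function of class }C^2),$$
where $c'$ and $c''$ are constants.

Hence on the disc $|\theta|\le\log2$ the right side of \eqref{gen} is a $C^2$ function plus $P(\theta)\log(1-\theta/\log2)$, where $P$ is a polynomial with $P(\log2)=2\pi^{-5/2}\sqrt{\log2}$. The $k$th Taylor coefficient of the $C^2$ part is $O(k^{-2}(\log2)^{-k})$. Therefore
$$\frac{2^{k+1/2}\,c_n^{(k)}}{\Gamma(k+\frac12)}=-\frac{2\,(\log2)^{1/2-k}}{\pi^{5/2}\,k}\Big(1+O\Big(\frac1k\Big)\Big),$$
which is the statement of the theorem.
\end{proof}

\end{document}
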